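\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Lip}{\mathcal{L}}
\newcommand{\Conv}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Gbar}{\overline{G}}

\title{The Poisson formula for locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{60J50, 60G50, 22D05, 20F65.}

\begin{abstract}
We give a geometric model for the Poisson boundary of every spread-out random walk with finite first moment on every locally compact second countable group. Any left-invariant metric of at most exponential growth can be changed, by a factor arbitrarily close to $1$, so that its horofunctions represent the bounded harmonic functions of all these random walks at once. The Poisson boundary is then the space of mean Busemann functions of sample paths. The proof rests on an analogue of the ray criterion which is both necessary and sufficient. For finitely generated groups one may use instead the horofunctions of the Cayley graphs, or the Martin boundary of a single killed simple random walk. The first moment cannot be replaced by finite entropy together with all moments of order less than one.
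\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact second countable group with left Haar measure $m$, and let $\mu$ be a Borel probability measure on $G$. Consider the random walk
$$x_n := g_1 g_2 \cdots g_n,$$
whose increments $g_i$ are independent with law $\mu$. Its \emph{Poisson boundary} is the measure space which records everything that can be read off a sample path at infinite time. Equivalently, it is the space on which the bounded $\mu$-harmonic functions have an integral representation. The definition is abstract, and the \emph{identification problem} asks for a model built from the geometry of $G$.

The prototype is Furstenberg's Poisson formula for semisimple Lie groups \cite{Fu}, in which one compact space, the flag manifold, serves all non-degenerate absolutely continuous measures. Since then the problem has been solved for one class of groups at a time. The main tools are the ray and strip criteria of Kaimanovich \cite{Ka}, which Forghani and Tiozzo \cite{FT} extended to spread-out measures with finite first moment on locally compact groups. These criteria are sufficient conditions. To use them one needs a candidate boundary and a geometric approximation of the sample paths, which usually come from nonpositive curvature. In the opposite direction, Chawla and Frisch \cite{CF} proved that a countable group with a non-trivial Poisson boundary has no topological model valid for all measures.

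In this paper we show that, under the assumptions on $\mu$ made in \cite{FT}, \emph{every} group has a geometric model, and that the underlying space does not depend on $\mu$.

\subsection{The Poisson formula}

By a \emph{metric} on $G$ we mean a continuous left-invariant pseudometric $d$, and we write $|g| := d(e,g)$. It is \emph{temperate} if $m\{g : |g| \leq R\} \leq Ce^{CR}$ for some $C$ and all $R$. Every group as above has a temperate metric \cite{HP}. The basic example is a word metric (see Remark \ref{R:word}). The measure $\mu$ has \emph{finite first moment} if $\int |g| \, d\mu < \infty$, and it is \emph{spread-out} if some power $\mu^{*r}$ is not singular with respect to $m$. On a discrete group all measures are spread-out.

To each $x \in G$ we attach the function
$$\varphi_x(y) := d(y,x) - d(e,x).$$
The \emph{horofunction compactification} $\Gbar$ is the closure of $\{\varphi_x : x \in G\}$ under pointwise convergence. We denote its closed convex hull by $\Conv$. Both are compact metrizable $G$-spaces. A \emph{limit distribution} of the random walk is a probability measure on $\Gbar$ of the form
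\begin{equation} \label{E:limit}
\eta = \lim_{j \to \infty} \frac{1}{N_j} \sum_{n=0}^{N_j - 1} \textup{law}(\varphi_{x_n}), \qquad N_j \to \infty.
\end{equation}
Limit distributions exist by compactness.

\begin{theorem}[Poisson formula] \label{T:main}
Let $G$ be a locally compact second countable group, let $d_0$ be a temperate metric on $G$, and let $\epsilon > 0$. There is a metric $d$ with $d_0 \leq d \leq (1+\epsilon) d_0$ such that the following holds, for every spread-out probability measure $\mu$ with finite first moment and every limit distribution \eqref{E:limit} on the horofunction compactification of $d$.
\begin{enumerate}
\item For each bounded $\mu$-harmonic function $f$ there is a bounded Borel function $F$ on $\Gbar$ such that
$$f(g) = \int_{\Gbar} F(g\varphi) \, d\eta(\varphi)$$
for all $g$ in the closed semigroup generated by the support of $\mu$.
\item The \emph{mean Busemann function} of the sample path,
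$$\beta(y) := \lim_{j \to \infty} \frac{1}{N_j} \sum_{n=0}^{N_j - 1} \big( d(y, x_n) - d(e, x_n) \big),$$
exists as a weak limit in $L^2(\PP)$. If $\lambda$ denotes the law of $\beta$, then $(\Conv, \lambda)$ is the Poisson boundary of $(G,\mu)$.
\item In particular, if the random walk converges almost surely in $\Gbar$, then $\Gbar$ with the hitting measure is the Poisson boundary.
\end{enumerate}
\end{theorem}

Nothing is assumed about the structure of $G$, and $\mu$ need not be symmetric or generating. The metric $d$ is given by an explicit formula in terms of $d_0$. To our knowledge the theorem is new even for finitely supported measures on finitely generated groups. We do not claim that the random walk converges in $\Gbar$: this fails already on $\ZZ$, and is the reason for the averages.

\subsection{A necessary and sufficient criterion}

The only property of $d$ that we use is that few points lie almost on the way from $e$ to $x$.

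\begin{definition} \label{D:narrow}
A metric $d$ is \emph{narrow} if for every $\epsilon > 0$ there is $s > 0$ such that
$$\sup_{x \in G} \int_G \exp\Big( -\epsilon |g| - s \big( d(e,g) + d(g,x) - d(e,x) \big) \Big) \, dm(g) < \infty.$$
\end{definition}

Taking $x = e$ shows that narrow metrics are temperate. A temperate metric which comes from an action on a CAT(0) space is narrow (Proposition \ref{P:cat0}), so narrowness may be seen as a counting form of strict convexity. Unlike nonpositive curvature, it is available on every group.

\begin{theorem}[Existence of narrow metrics] \label{T:narrow}
For every temperate metric $d_0$ on $G$ and every $\epsilon > 0$ there is a narrow metric $d$ with $d_0 \leq d \leq (1+\epsilon) d_0$.
\end{theorem}

For such a metric, approximation by rays can be replaced with approximation by horofunctions.

\begin{theorem}[Horofunction approximation] \label{T:criterion}
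Let $d$ be a narrow metric on $G$, and let $\mu$ be spread-out with finite first moment. A $\mu$-boundary $(B,\lambda)$ is the Poisson boundary if and only if there is a Borel map $b \mapsto \beta_b$ from $B$ to $\Conv$ such that almost surely
$$\lim_{n \to \infty} \frac{|x_n| + \beta_{x_\infty}(x_n)}{n} = 0,$$
where $x_\infty \in B$ is the boundary point of the sample path.
\end{theorem}

\subsection{Cayley graphs}

Now let $G$ be finitely generated. For a finite symmetric generating set $S$, let $d_S$ be the word metric and $\ell_S = \ell_S(\mu)$ the rate of escape. Word metrics need not be narrow, and the horofunctions of one Cayley graph may miss part of the Poisson boundary (Example \ref{Ex:product}). A different argument shows that all Cayley graphs together miss nothing.

Let $\widehat{G}$ be the closure of the diagonal image of $G$ in the product of the horofunction compactifications of all the metrics $d_S$. Equivalently, $\widehat{G}$ is the Stone space of the Boolean algebra generated by the \emph{half-spaces}
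$$\{ x \in G : d_S(a,x) < d_S(b,x) \},$$
where $\{a,b\}$ is an edge of some Cayley graph. This compact metrizable space depends only on the group. Limit distributions on $\widehat{G}$ are defined as in \eqref{E:limit}, and each of them gives a mean Busemann function $\beta^S$ for every $S$.

\begin{theorem}[Cayley graphs determine the Poisson boundary] \label{T:cayley}
Let $G$ be finitely generated, and let $\mu$ have finite first moment in a word metric.
\begin{enumerate}
\item For every limit distribution $\eta$ on $\widehat{G}$, the Poisson formula of Theorem \ref{T:main}(1) holds on $(\widehat{G}, \eta)$. Moreover, the space of families $(\beta^S)_S$, with their joint law, is the Poisson boundary.
\item A $\mu$-boundary $B$ is the Poisson boundary if and only if for every $S$ there is an equivariant Borel map $b \mapsto \beta^S_b$, from $B$ to the $1$-Lipschitz functions on $(G,d_S)$ vanishing at $e$, such that $\beta^S_{x_\infty}(x_n)/n \to -\ell_S$ almost surely.
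\end{enumerate}
\end{theorem}

The ``only if'' part of (2) is in essence the law of large numbers of Karlsson and Ledrappier \cite{KL06, KL07}. The ``if'' part says that this law characterizes the Poisson boundary.

\subsection{Applications}

It is classical that the Martin boundary of a random walk carries the Poisson boundary of the same walk. It turns out to carry those of the other walks as well.

\begin{theorem} \label{T:martin}
Let $\kappa$ be a symmetric, finitely supported, generating probability measure on a discrete group $G$, with spectral radius $\varrho$, and let $0 < z < 1/\varrho$. Then the conclusions of Theorem \ref{T:main} hold on the Martin compactification of the Green function $\sum_n z^n \kappa^{*n}$, for every probability measure $\mu$ with finite first moment in a word metric.
\end{theorem}

If $G$ is non-amenable one may take $z = 1$, which gives the usual Martin compactification of the simple random walk.

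The next application concerns the asymptotic entropy $h(\mu)$. Its continuity and that of the rate of escape are usually treated as parallel problems (see \cite{EK}). On every group, one implies the other.

\begin{corollary} \label{C:continuity}
Let $\mu_k \to \mu$ be probability measures supported in a fixed finite subset of a finitely generated group. If $\ell_S(\mu_k) \to \ell_S(\mu)$ for every $S$, then $h(\mu_k) \to h(\mu)$.
\end{corollary}

\subsection{The moment condition}

On a non-elementary hyperbolic group, the Gromov boundary serves all generating measures of finite entropy \cite{CFFT}. One might hope for the same generality in Theorem \ref{T:main}. This is impossible, whatever space one uses.

\begin{theorem} \label{T:sharp}
Let $G = (\ZZ/2\ZZ) \wr \ZZ$, let $X$ be any compact metrizable $G$-space, and let $o \in X$. There is a probability measure $\mu$, whose support generates $G$ as a semigroup, such that:
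\begin{enumerate}
\item $\mu$ has finite entropy, and finite moments of all orders $p < 1$ in the word metric;
\item the Poisson boundary of $(G,\mu)$ is non-trivial;
\item every limit point of $\frac{1}{N} \sum_{n < N} \mu^{*n} * \delta_o$ is $G$-invariant, so all its Poisson integrals are constant.
\end{enumerate}
\end{theorem}

In particular, no metrizable compactification of this group realizes the Poisson boundaries of all measures of finite entropy. By comparison, the measures constructed in \cite{CF} have infinite entropy on free groups, and are expected there to have infinite entropy in general.

\subsection{Historical remarks}

The entropy theory of the Poisson boundary is due to Kaimanovich--Vershik \cite{KV} and Derriennic \cite{De80, De86}, following Avez. Its conditional form is due to Kaimanovich \cite{Ka}. Proposition \ref{P:entropy} is a version of their results for stationary spaces. The reduction of spread-out measures to bounded densities uses a measure introduced by Willis \cite{Wi}, as in \cite{FT}.

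Identifications valid for a whole class of measures are known, among other cases, for hyperbolic groups and discrete subgroups of semisimple groups \cite{Ka, CFFT}, for groups acting on nonpositively curved spaces \cite{KM, FT}, for acylindrical actions on hyperbolic spaces \cite{MT}, and for wreath products \cite{LP, FS}. For groups acting on CAT(0) cube complexes, Nevo and Sageev \cite{NS} describe the boundary by half-spaces. Where they apply, these results are more explicit than ours, since we do not compute $\Gbar$.

Karlsson and Ledrappier \cite{KL06, KL07} showed that the rate of escape is always detected by a horofunction, and by a stationary measure on $\Gbar$. Lemma \ref{L:KL} is their result. They deduced that, if the Poisson boundary is trivial, the rate of escape comes from a homomorphism to $\mathbb{R}$. Our contribution is the opposite implication, from horofunctions to the whole boundary. The Martin compactification is the horofunction compactification of the Green metric \cite{BB, BHM}. Hence, for a \emph{single} symmetric transient walk on a discrete group, some metric has the properties (1)--(3) of Theorem \ref{T:main}. That metric is defined from the walk itself, and need not be comparable to a word metric.

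Two ingredients come from other subjects. Theorem \ref{T:narrow} uses a subconvolutive weight, a device from the theory of weighted $L^p$ algebras. Kuznetsova \cite{Ku} constructed such weights on all $\sigma$-compact groups. Theorem \ref{T:cayley} uses the second moment argument behind the leftover hash lemma \cite{ILL}.

\section{Stationary spaces and entropy}

\subsection{Stationary spaces}

A \emph{stationary space} is a standard Borel $G$-space $X$ with a probability measure $\eta$ such that $\mu * \eta = \eta$. By Kolmogorov's extension theorem, we can define on the same probability space as the increments a sequence $\xi_0, \xi_1, \dots$ of random points of $X$ such that
\begin{equation} \label{E:process}
\xi_{n-1} = g_n \xi_n, \qquad \xi_n \textup{ has law } \eta \textup{ and is independent of } \F_n := \sigma(g_1, \dots, g_n).
\end{equation}
These properties determine the joint law. We write $\xi := \xi_0 = x_n \xi_n$. The shifted family $(\xi_n, g_{n+1}, g_{n+2}, \dots)$ is independent of $\F_n$, and has the same law as $(\xi, g_1, g_2, \dots)$.

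The space is a \emph{$\mu$-boundary} if $\xi$ is almost surely a function of the sample path. In that case $\xi$ is the boundary point $x_\infty$. A Borel map $\psi$ from $X$ to another $G$-space is \emph{equivariant} if $\psi(g\zeta) = g\psi(\zeta)$ for $\mu \otimes \eta$-almost every $(g,\zeta)$.

A bounded Borel function $f$ on $G$ is \emph{$\mu$-harmonic} if $f(g) = \int f(gy) \, d\mu(y)$ for all $g$. The martingale $f(x_n)$ then converges almost surely to a limit $f_\infty$. These limits generate the $\sigma$-algebra of shift-invariant events of the sample path, which defines the Poisson boundary.

\begin{definition}
A stationary space is \emph{full} if, for every bounded $\mu$-harmonic function $f$, the limit $f_\infty$ is almost surely equal to a Borel function of $\xi$.
\end{definition}

Thus a $\mu$-boundary is the Poisson boundary if and only if it is full.

\subsection{Mutual information}

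The \emph{mutual information} $I(U;V)$ of two random variables is the relative entropy of their joint law with respect to the product $P_U \otimes P_V$ of their laws. For variables with values in standard Borel spaces we use the following facts (see \cite{Gr}):
\begin{itemize}
\item the chain rule and the data processing inequality;
\item $I(U;V \mid W) = 0$ if and only if $U$ and $V$ are conditionally independent given $W$;
\item if $\Phi \geq 0$, $\int \Phi \, d(P_U \otimes P_V) \leq 1$ and $\log \Phi(U,V)$ is integrable, then
\begin{equation} \label{E:variational}
I(U;V) \geq \EE \log \Phi(U,V).
\end{equation}
\end{itemize}

The \emph{Furstenberg entropy} of a stationary space is $h(\eta) := I(g_1; \xi)$. Given $\F_{i-1}$, the points $\xi$ and $\xi_{i-1}$ determine each other, and the pair $(g_i, \xi_{i-1})$ is independent of $\F_{i-1}$. So the chain rule gives
\begin{equation} \label{E:additive}
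I(g_1, \dots, g_n; \xi) = \sum_{i=1}^n I(g_i; \xi_{i-1}) = n \, h(\eta).
\end{equation}

\subsection{The entropy criterion} \label{S:entropy}

Suppose that $\mu$ has a density bounded by $K$, and finite first moment for a temperate metric. The density $\rho_n$ of $\mu^{*n}$ is also bounded by $K$. For large $a$, a multiple $w$ of $e^{-a|g|}$ is a probability density. Since $\log w(x_n)$ is integrable and $\EE[w(x_n)/\rho_n(x_n)] \leq 1$, the variable $\log \rho_n(x_n)$ is integrable, and
$$-\log K \leq H_n := -\EE \log \rho_n(x_n) \leq -\EE \log w(x_n) = O(n).$$
Put $h := \limsup_n H_n/n < \infty$. For a discrete group with counting measure, $H_n$ is the Shannon entropy and $h = h(\mu)$ is the asymptotic entropy.

\begin{proposition} \label{P:entropy}
Under these assumptions, every stationary space satisfies $h(\eta) \leq h$. If equality holds, then the space is full.
\end{proposition}

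\begin{proof}
Let $f$ be a bounded harmonic function and let $n > k$. The pair $(\xi, f_\infty)$ is a function of $x_n$ and of the shifted family $(\xi_n, g_{n+1}, \dots)$. Hence it is conditionally independent of $\F_k$ given $x_n$. By data processing and the left invariance of $m$,
$$I(g_1, \dots, g_k; \xi, f_\infty) \leq I(g_1, \dots, g_k; x_n) = \EE \log \frac{\rho_{n-k}(x_k^{-1} x_n)}{\rho_n(x_n)} = H_n - H_{n-k}.$$
Average over $n = 2k, 3k, \dots, jk$ and let $j \to \infty$. With \eqref{E:additive}, this yields
$$k \, h(\eta) = I(g_1, \dots, g_k; \xi) \leq I(g_1, \dots, g_k; \xi, f_\infty) \leq k h.$$
If $h(\eta) = h$, then $I(g_1, \dots, g_k; f_\infty \mid \xi) = 0$ for all $k$. So, given $\xi$, the variable $f_\infty$ is independent of the whole sample path, and in particular of itself. It is therefore a function of $\xi$.
\end{proof}

\section{Horofunctions} \label{S:horo}

In this section $d$ is any metric on $G$, and $\mu$ has finite first moment. By Kingman's theorem, $|x_n|/n$ converges almost surely and in $L^1$ to a constant $\ell$, the \emph{rate of escape}.

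Let $\Lip$ be the set of $1$-Lipschitz functions on $(G,d)$ which vanish at $e$, with the topology of pointwise convergence. It is compact and convex, and it is metrizable because $G$ is separable and $d$ is continuous. The formula
$$(g\varphi)(y) := \varphi(g^{-1}y) - \varphi(g^{-1})$$
defines a continuous affine action of $G$ on $\Lip$, with $g\varphi_x = \varphi_{gx}$. So $\Gbar \subseteq \Conv \subseteq \Lip$ are invariant compact sets. The \emph{Busemann cocycle} $c(g,\varphi) := \varphi(g^{-1})$ is affine in $\varphi$ and satisfies
\begin{equation} \label{E:cocycle}
c(gg', \varphi) = c(g, g'\varphi) + c(g', \varphi), \qquad c(g,\varphi) = -(g\varphi)(g), \qquad |c(g,\varphi)| \leq |g|.
\end{equation}
We say that a stationary measure $\eta$ on $\Lip$ \emph{computes the drift} if $\int c \, d(\mu \otimes \eta) = \ell$.

\begin{lemma}[Karlsson--Ledrappier] \label{L:KL}
Every limit distribution is stationary and computes the drift. If a stationary measure on $\Lip$ computes the drift, then almost surely
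$$|x_n| + \xi(x_n) = o(n).$$
\end{lemma}

\begin{proof}
Let $\eta_N := \frac1N \sum_{n<N} \textup{law}(\varphi_{x_n})$. Then $\| \mu * \eta_N - \eta_N \| \leq 2/N$, so every limit is stationary. Since $c(g, \varphi_x) = |gx| - |x|$, we have
$$\int c \, d(\mu \otimes \eta_N) = \frac1N \sum_{n<N} \big( \EE|x_{n+1}| - \EE|x_n| \big) = \frac{\EE|x_N|}{N} \to \ell.$$
The function $\varphi \mapsto \int c(g,\varphi) \, d\mu(g)$ is continuous by dominated convergence, and the first claim follows.

By \eqref{E:cocycle}, $-\xi(x_n) = c(x_n, \xi_n) = \sum_{i=1}^n c(g_i, \xi_i)$. The terms form a stationary integrable sequence with mean $\ell$. By Birkhoff's theorem, $-\xi(x_n)/n$ converges almost surely to a variable with mean $\ell$. As $-\xi(x_n) \leq |x_n|$, this variable is at most $\ell$, hence equal to $\ell$.
\end{proof}

A limit distribution need not be a $\mu$-boundary, but averaging turns it into one.

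\begin{lemma} \label{L:mean}
Let $\eta$ be a limit distribution as in \eqref{E:limit}, and let $\bar\beta := \int \varphi \, d\eta(\varphi) \in \Conv$ be its barycenter.
\begin{enumerate}
\item The limit $\beta := \lim_n x_n \bar\beta$ exists in $\Conv$ almost surely. Each value $\beta(y)$ is of the form $f_\infty$ for a bounded harmonic function $f$.
\item If $\lambda$ is the law of $\beta$, then $(\Conv, \lambda)$ is a $\mu$-boundary with boundary point $\beta$, and $|x_n| + \beta(x_n) = o(n)$ almost surely.
\item For every $y$, the averages $\frac{1}{N_j} \sum_{n < N_j} \varphi_{x_n}(y)$ converge to $\beta(y)$ weakly in $L^2(\PP)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $g \mapsto (g\bar\beta)(y) = \int (g\varphi)(y) \, d\eta(\varphi)$ is harmonic and bounded by $|y|$. Apply martingale convergence for $y$ in a countable dense set, and use equicontinuity.

(2) As a function of the increments, $\beta(g_1, g_2, \dots) = g_1 \beta(g_2, g_3, \dots)$. So the variables $\beta(g_{n+1}, g_{n+2}, \dots)$ satisfy \eqref{E:process} for the measure $\lambda$, and $(\Conv,\lambda)$ is a $\mu$-boundary. The barycenter of $\lambda$ is $\bar\beta$ and $c$ is affine, so $\lambda$ computes the drift. Now apply Lemma \ref{L:KL}.

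(3) For $n \geq k$ we have $\EE[\varphi_{x_n} \mid \F_k] = x_k \, \EE[\varphi_{x_{n-k}}]$. Hence the conditional expectations of the averages given $\F_k$ converge boundedly to $(x_k \bar\beta)(y) = \EE[\beta(y) \mid \F_k]$. This holds for every $k$, and the averages are bounded by $|y|$. Weak convergence follows.
\end{proof}

\section{Narrow metrics} \label{S:narrow}

We construct narrow metrics by adding to $d_0$ a small multiple of the logarithm of a weighted sum over paths. The convolution of two nonnegative functions is $(u * v)(x) := \int u(g) v(g^{-1}x) \, dm(g)$.

\begin{proof}[Proof of Theorem \ref{T:narrow}]
Write $|g|_0 := d_0(e,g)$. Choose $a > 0$ such that $e^{-a|g|_0}$ is integrable, and let $w$ be the multiple of this function with integral $1$. Define
$$W := \sum_{n \geq 1} \frac{w^{*n}}{n^2}, \qquad V := -\log W.$$
Since $w^{*n} \leq \sup w$, the function $W$ is positive and bounded. For all $x, y$ we have
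\begin{equation} \label{E:harnack}
W(yx) \geq e^{-a|y|_0} W(x), \qquad W(xy) \geq e^{-a|y|_0} W(x).
\end{equation}
Indeed, both inequalities hold for $w$. They pass to $w^{*n}$, because a left translation acts on the first factor of a convolution and a right translation acts on the last. Moreover, if $i + j = n$ then one of $i, j$ is at least $n/2$, so $\sum_{i+j=n} i^{-2} j^{-2} \leq 16 n^{-2}$. Therefore
\begin{equation} \label{E:subconv}
W * W \leq 16 \, W.
\end{equation}
Combining \eqref{E:subconv} and \eqref{E:harnack}, we get
$$16 \, W(xy) \geq \int W(xu) W(u^{-1}y) \, dm(u) \geq W(x) W(y) \int e^{-2a|u|_0} \, dm(u).$$
That is, $V(xy) \leq V(x) + V(y) + C_1$ for a constant $C_1$.

To remove the constant, set
$$p(g) := \sup_{y \in G} \big( V(gy) - V(y) \big).$$
Then $p(gg') \leq p(g) + p(g')$, and $p(g) \leq a|g|_0$ by \eqref{E:harnack}. Taking $V(y)$ close to $\inf V$, which is finite, shows that $p \geq 0$. Finally,
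\begin{equation} \label{E:pV}
V(g) - V(e) \leq p(g) \leq V(g) + C_1.
\end{equation}
We define
$$|g| := |g|_0 + \frac{\epsilon}{2a} \big( p(g) + p(g^{-1}) \big), \qquad d(x,y) := |x^{-1}y|.$$
This function is symmetric and subadditive, and $d_0 \leq d \leq (1+\epsilon) d_0$. The upper bound implies that $d$ is continuous.

Put $s := 2a/\epsilon$. The functions $|g|_0$ and $p(g^{-1})$ are subadditive, so by \eqref{E:pV}
$$s \big( |g| + |g^{-1}x| - |x| \big) \geq p(g) + p(g^{-1}x) - p(x) \geq V(g) + V(g^{-1}x) - V(x) - C_2,$$
where $C_2 := 2V(e) + C_1$. Hence, for every $x$,
$$\int e^{-s(|g| + |g^{-1}x| - |x|)} \, dm(g) \leq e^{C_2} \frac{(W * W)(x)}{W(x)} \leq 16 \, e^{C_2}.$$
So $d$ is narrow.
\end{proof}

The bound in Definition \ref{D:narrow} survives both limits and averages.

\begin{lemma} \label{L:hull}
If $d$ is narrow, then for every $\epsilon > 0$ there are $s, C > 0$ such that
$$\int_G \exp\big( -\epsilon|g| - s(|g| + \varphi(g)) \big) \, dm(g) \leq C \qquad \textup{for all } \varphi \in \Conv.$$
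\end{lemma}

\begin{proof}
For $\varphi = \varphi_x$ this is the definition. The integral is a convex function of $\varphi$, and it is lower semicontinuous by Fatou's lemma.
\end{proof}

\begin{remark} \label{R:word}
On a compactly generated group, the word length $|\cdot|_S$ of a compact symmetric generating neighbourhood of $e$ has at most exponential growth \cite[Section 5]{FT}, but it need not be continuous. To correct this, let $\psi$ be a continuous probability density with compact support, and set $u(y) := \int \psi(v) |v^{-1}y|_S \, dm(v)$. Then $u - |\cdot|_S$ is bounded, and
$$u(gy) - u(y) = \int \big( \psi(gv) - \psi(v) \big) \big( |v^{-1}y|_S - |y|_S \big) \, dm(v)$$
tends to $0$ uniformly in $y$ as $g \to e$. So $|g|_0 := \sup_y |u(gy) - u(y)|$ defines a temperate metric in our sense, at bounded distance from the word metric.
\end{remark}

\section{Horofunction approximation}

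We prove Theorem \ref{T:criterion} for arbitrary stationary spaces, so that it also applies to limit distributions.

\begin{theorem} \label{T:full}
Let $d$ be narrow, and let $\mu$ be spread-out with finite first moment. A stationary space $(X,\eta)$ is full if and only if there is a Borel map $\zeta \mapsto \beta_\zeta$ from $X$ to $\Conv$ such that
\begin{equation} \label{E:approx}
|x_n| + \beta_\xi(x_n) = o(n) \qquad \textup{almost surely.}
\end{equation}
\end{theorem}

Necessity follows from Section \ref{S:horo}. If the space is full, then by Lemma \ref{L:mean}(1) a mean Busemann function is a Borel function of $\xi$, and it satisfies \eqref{E:approx} by Lemma \ref{L:mean}(2). We prove sufficiency in two steps.

\subsection{Bounded densities} \label{S:bounded}

Suppose that $\mu$ has a bounded density and that \eqref{E:approx} holds. Fix $\epsilon > 0$, take $s$ and $C$ from Lemma \ref{L:hull}, and put
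$$q(g, \zeta) := C^{-1} \exp\big( -\epsilon|g| - s(|g| + \beta_\zeta(g)) \big).$$
Then $\int q(g,\zeta) \, dm(g) \leq 1$ for every $\zeta$. Hence $\Phi(g,\zeta) := q(g,\zeta)/\rho_n(g)$ has integral at most $1$ with respect to $\mu^{*n} \otimes \eta$. By \eqref{E:additive} and \eqref{E:variational},
$$n \, h(\eta) \geq I(x_n; \xi) \geq H_n - \epsilon \, \EE|x_n| - s \, \EE\big[ |x_n| + \beta_\xi(x_n) \big] - \log C.$$
We have $0 \leq |x_n| + \beta_\xi(x_n) \leq 2\sum_{i \leq n} |g_i|$, so after division by $n$ these variables are uniformly integrable. By \eqref{E:approx}, the last expectation is $o(n)$. Thus $h(\eta) \geq h - \epsilon \ell$. Since $\epsilon$ is arbitrary, Proposition \ref{P:entropy} shows that the space is full.

\subsection{Spread-out measures} \label{S:stopping}

In general we can write $\mu^{*r} = \alpha + \gamma$, where $\gamma \geq 0$ and $\alpha$ is a non-zero measure with density bounded by some $K$. Cut the increments into consecutive blocks of length $r$. Using auxiliary randomness independent of everything else, mark each block with probability $d\alpha/d\mu^{*r}$, evaluated at the product of the block. Let $\tau_k$ be the time at which the $k$th marked block ends, with $\tau_0 := 0$.

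The elements $g'_k := x_{\tau_{k-1}}^{-1} x_{\tau_k}$ are independent, with common law
$$\theta := \sum_{i \geq 0} \gamma^{*i} * \alpha.$$
The density of $\theta$ is at most $K \sum_i \|\gamma\|^i < \infty$. By Wald's identity, its first moment is at most $\EE\tau_1 \int |g| \, d\mu < \infty$.

Conditioning on the value of $\tau_k$ shows that $\xi_{\tau_k}$ has law $\eta$ and is independent of $g'_1, \dots, g'_k$. So $\eta$ is $\theta$-stationary, and $(g'_k, \xi_{\tau_k})$ is the corresponding process \eqref{E:process}, with the same point $\xi$. Since $\tau_k/k \to \EE\tau_1$ almost surely, condition \eqref{E:approx} holds for the walk $(x_{\tau_k})$. By Section \ref{S:bounded}, the space is full for $\theta$.

Finally, a bounded $\mu$-harmonic function $f$ is $\theta$-harmonic by optional stopping. Hence $f_\infty = \lim_k f(x_{\tau_k})$ is a function of $\xi$. This proves Theorems \ref{T:full} and \ref{T:criterion}. \qed

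\subsection{Proof of the Poisson formula}

\begin{lemma} \label{L:formula}
Let $\mu$ be spread-out and let $(X,\eta)$ be full. For each bounded harmonic function $f$ there is a bounded Borel function $F$ on $X$ such that $f(g) = \int F(g\zeta) \, d\eta(\zeta)$ on the closed semigroup generated by the support of $\mu$.
\end{lemma}

\begin{proof}
Write $f_\infty = F(\xi)$ with $F$ bounded, and let $f'(g) := \int F(g\zeta) \, d\eta(\zeta)$. This function is bounded and harmonic. By \eqref{E:process}, almost surely
$$f(x_n) = \EE[F(x_n \xi_n) \mid \F_n] = f'(x_n).$$
Both $f$ and $f'$ are harmonic for the absolutely continuous measure $\theta$ above. They are therefore continuous, since translation is continuous in $L^1(m)$. So they agree on the support of every $\mu^{*n}$, and on the closure of the union of these supports.
\end{proof}

Theorem \ref{T:main} follows from Theorem \ref{T:narrow} and the next statement.

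\begin{corollary} \label{C:narrow}
Conclusions (1)--(3) of Theorem \ref{T:main} hold for every narrow metric.
\end{corollary}

\begin{proof}
By Lemma \ref{L:KL}, the space $(\Gbar, \eta)$ satisfies \eqref{E:approx} with $\beta_\zeta = \zeta$. So it is full, and Lemma \ref{L:formula} gives (1). By Lemma \ref{L:mean}, the mean Busemann function exists, and $(\Conv, \lambda)$ is a $\mu$-boundary which satisfies \eqref{E:approx}. So it is the Poisson boundary, which is (2). If $\varphi_{x_n}$ converges almost surely, then its limit equals $\beta$ by Lemma \ref{L:mean}(3), and (3) follows.
\end{proof}

\section{Cayley graphs}

In this section $G$ is finitely generated, and $\mu$ has finite first moment in a word metric. We write $\Lip_S$ for the space $\Lip$ of the metric $d_S$. Two classical facts will be used:
\begin{itemize}
\item Shannon's theorem \cite{KV, De80}: almost surely, $-\frac1n \log \mu^{*n}(x_n) \to h$;
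\item Guivarc'h's inequality \cite{Gu}: if $e \in S$, then $h \leq \ell_S \log \# S$.
\end{itemize}

\begin{example} \label{Ex:product}
One Cayley graph is not enough. On a product of two non-abelian free groups, the maximum of the two tree metrics is a word metric. Let $\mu$ be the product of the simple random walk on the first factor and the lazy simple random walk on the second. The first coordinate escapes faster, so $\varphi_{x_n}$ converges to a Busemann function of the first tree. The limit carries no information about the boundary point of the second coordinate.
\end{example}

The main step is the following proposition. Its idea is that, if $\xi$ leaves exponentially many possibilities for $x_n$, then two consecutive pieces of the walk can be correlated without any cocycle over $X$ noticing. The correlated products are few. Declaring them to be generators gives a Cayley graph in which the walk is too slow for its entropy.

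\begin{proposition} \label{P:cayley}
Let $(X,\eta)$ be a stationary space. Suppose that for every finite symmetric generating set $S$ there is an equivariant Borel map $\zeta \mapsto \beta^S_\zeta$ from $X$ to $\Lip_S$ such that $\beta^S_\xi(x_n)/n \to -\ell_S$ almost surely. Then $h(\eta) = h$, and the space is full.
\end{proposition}

\begin{proof}
By Proposition \ref{P:entropy}, it is enough to rule out $h(\eta) < h$. Assume that this inequality holds.

\smallskip
\emph{Step 1: the conditional law of $x_n$ has small atoms.}
For $v$ in the support of $\mu^{*n}$, stationarity gives $v\eta \ll \eta$. Let $r(v, \cdot)$ be the density. By \eqref{E:process}, the conditional law of $x_n$ given $\xi = \zeta$ is
$$\pi_n^\zeta(v) := \mu^{*n}(v) \, r(v,\zeta).$$
The chain rule for densities gives $r(x_n, \xi) = \prod_{i \leq n} r(g_i, \xi_{i-1})$, and $\log r(g_1, \xi)$ is integrable with mean $h(\eta)$. By the theorems of Birkhoff and Shannon,
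$$\frac1n \log \pi_n^\xi(x_n) \to Z \qquad \textup{almost surely},$$
where $Z$ is invariant under the shift and has mean $h(\eta) - h < 0$. Choose $0 < \delta < h$ such that the event $E := \{Z < -2\delta\}$ has positive probability.

We claim that we may assume $\PP(E) = 1$. Write $\PP(E \mid \xi) = \psi(\xi)$. As $E$ is shift-invariant, $\PP(E \mid \F_n, \xi_n) = \psi(\xi_n)$. This is a martingale converging to $1_E$, and its terms all have the same $L^2$ norm. So $\psi(\xi_n) = 1_E$ for every $n$. Consequently, conditioning on $E$ gives the process \eqref{E:process} of the stationary measure $\eta(\, \cdot \mid \psi = 1)$. This preserves the hypotheses of the proposition and the conditional laws $\pi_n^\zeta$. After this replacement,
\begin{equation} \label{E:atoms}
t_n := \PP\big( \pi_n^\xi(x_n) > e^{-2\delta n} \big) \to 0.
\end{equation}

\smallskip
\emph{Step 2: a colouring which is almost independent of $\xi$.}
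Let $A_n := \{ v : \mu^{*n}(v) \geq e^{-n(h + \delta/4)} \}$. Then $\# A_n \leq e^{n(h+\delta/4)}$ and $\mu^{*n}(A_n) \to 1$. Put $J := \lceil e^{\delta n} \rceil$, and colour the elements of $G$ independently and uniformly with $J$ colours. Call the colouring $\chi$. The expected number of pairs $(u,v) \in A_n^2$ with $\chi(u) = \chi(v)$ is at most
$$\# A_n + (\# A_n)^2/J \leq 2 e^{n(2h - \delta/2)}.$$

Fix $\zeta$, and let $\pi$ be the restriction of $\pi_n^\zeta$ to its atoms of mass at most $e^{-2\delta n}$. The $\pi$-mass of a colour class has mean $\|\pi\|/J$, and its variance is at most $\sum_v \pi(v)^2/J \leq e^{-2\delta n}/J$. Hence
$$\EE_\chi \sum_{j=1}^J \Big| \pi_n^\zeta(\chi^{-1}(j)) - \frac1J \Big| \leq \sqrt{J e^{-2\delta n}} + 2(1 - \|\pi\|).$$
The integral of the right-hand side over $\zeta$ is $\sqrt{J e^{-2\delta n}} + 2t_n$, which tends to $0$ by \eqref{E:atoms}. By Markov's inequality, we can therefore fix for each $n$ a colouring $\chi_n$ such that:
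\begin{itemize}
\item[(a)] the set $T_n := \{ uv : u, v \in A_n, \ \chi_n(u) = \chi_n(v) \}$ has at most $6 e^{n(2h - \delta/2)}$ elements;
\item[(b)] the law of $(\chi_n(x_n), \xi)$ is within $o(1)$, in total variation, of the product of its marginals.
\end{itemize}

Given the whole process, draw $u_n$ from $\mu^{*n}$ conditioned on having the colour $\chi_n(x_n)$. Then $u_n$ has law $\mu^{*n}$. In particular, $u_n x_n \in T_n$ with probability tending to $1$. The pair $(u_n, \xi)$ is obtained from $(\chi_n(x_n), \xi)$ by applying a Markov kernel to the first coordinate, so (b) gives
\begin{equation} \label{E:tv}
\big\| \textup{law}(u_n, \xi) - \mu^{*n} \otimes \eta \big\| \to 0.
\end{equation}

\smallskip
\emph{Step 3: the generating set.}
Fix a word length $|\cdot|_0$. Choose $b > 0$ so small that its ball of radius $\lceil bn \rceil$ has $O(e^{nh})$ elements. Let $S = S_n$ be the union of this ball with $T_n$ and $T_n^{-1}$. By (a),
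\begin{equation} \label{E:size}
\log \# S \leq n(2h - \delta/2) + O(1).
\end{equation}
We have $|g|_S \leq 1 + |g|_0/(bn)$. So the variables $|x_n|_{S_n}$ and $|u_n|_{S_n}$, for $n \geq 1$, are uniformly integrable. Since $u_n x_n \in S$ with probability tending to $1$, it follows that
\begin{equation} \label{E:short}
\EE|u_n x_n|_S \leq 1 + o(1).
\end{equation}

Let $\sigma(g,\zeta) := c(g, \beta^S_\zeta)$, so that $|\sigma(g,\zeta)| \leq |g|_S$. By equivariance and \eqref{E:cocycle},
$$-\beta^S_\xi(x_k) = \sigma(x_k, \xi_k) = \sum_{i=1}^k \sigma(g_i, \xi_i).$$
Keep $S$ fixed and let $k \to \infty$. The hypothesis and Birkhoff's theorem show that each term of the sum has mean $\ell_S$. Therefore
$$\EE \, \sigma(x_n, \xi_n) = \int \sigma \, d(\mu^{*n} \otimes \eta) = n \ell_S.$$
For any $M$, splitting the integrals according to whether $|g|_S \leq M$ gives
$$\big| \EE \, \sigma(u_n, \xi) - n\ell_S \big| \leq M \big\| \textup{law}(u_n, \xi) - \mu^{*n} \otimes \eta \big\| + 2 \, \EE\big[ |u_n|_S \, 1_{\{|u_n|_S > M\}} \big].$$
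By \eqref{E:tv} and uniform integrability, the left-hand side tends to $0$.

Since $\beta^S_\xi = x_n \beta^S_{\xi_n}$, the cocycle identity yields
$$\sigma(u_n, \xi) + \sigma(x_n, \xi_n) = c(u_n x_n, \beta^S_{\xi_n}) \leq |u_n x_n|_S.$$
Taking expectations and using \eqref{E:short}, we obtain $2n\ell_S \leq 1 + o(1)$. Guivarc'h's inequality and \eqref{E:size} now give
$$h \leq \ell_S \log \# S \leq h - \delta/4 + o(1),$$
which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cayley}]
(1) A limit distribution on $\widehat{G}$ is stationary, and its projection to each $\Lip_S$ is a limit distribution for $d_S$. By Lemma \ref{L:KL}, the projections satisfy the hypothesis of Proposition \ref{P:cayley}. So $(\widehat{G}, \eta)$ is full, and Lemma \ref{L:formula} applies. As in Lemma \ref{L:mean}(2), the law of $(\beta^S)_S$ makes the countable product $\prod_S \Lip_S$ a $\mu$-boundary whose projections satisfy the same hypothesis. So it is the Poisson boundary.

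(2) The condition is sufficient by Proposition \ref{P:cayley}. Conversely, on the Poisson boundary a mean Busemann function of $d_S$ is a Borel function of $x_\infty$, by Lemma \ref{L:mean}(1). It is equivariant and has the required asymptotics by Lemma \ref{L:mean}(2).
\end{proof}

\section{Applications}

\subsection{Martin boundaries}

\begin{proof}[Proof of Theorem \ref{T:martin}]
Let $\mathcal{G} := \sum_{n \geq 0} z^n \kappa^{*n}$ and $|x| := -\log(\mathcal{G}(x)/\mathcal{G}(e))$. The ratio $\mathcal{G}(x)/\mathcal{G}(e)$ is the generating function of the first passage time to $x$. Hence $|\cdot|$ is subadditive and symmetric, and defines a metric, the Green metric \cite{BB}. By subadditivity it is at most a multiple of a word metric, so $\mu$ has finite first moment for it. Since $\kappa^{*n} \leq \varrho^n$ and $\kappa$ is finitely supported, $\mathcal{G}$ decays exponentially in the word length. So the metric is temperate.

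The Martin kernel is
$$K(g,x) := \mathcal{G}(g^{-1}x)/\mathcal{G}(x) = e^{-\varphi_x(g)},$$
so the Martin compactification is $\Gbar$. By Corollary \ref{C:narrow}, it remains to check that the metric is narrow.

Let $B_R$ be its ball of radius $R$. We have $z^n \kappa^{*n} * \mathcal{G} \leq \mathcal{G}$ and $K(g,x) \leq e^{|g|}$. Therefore
$$\sum_{g \in B_R} z^n \kappa^{*n}(g) K(g,x) \leq \min\big\{ 1, \ (z\varrho)^n e^R \, \# B_R \big\}.$$
Summing over $n$, we obtain
$$\sum_{g \in B_R} e^{-(|g| + \varphi_x(g))} = \frac{1}{\mathcal{G}(e)} \sum_{g \in B_R} \mathcal{G}(g) K(g,x) \leq C(R+1),$$
with $C$ independent of $x$ and $R$. So Definition \ref{D:narrow} holds with $s = 1$ for every $\epsilon$.
\end{proof}

\subsection{Continuity of the entropy}

\begin{proof}[Proof of Corollary \ref{C:continuity}]
As $h = \inf_n H_n/n$, we have $\limsup_k h(\mu_k) \leq h(\mu)$. For the other direction we use lower semicontinuity of the Furstenberg entropy, as in \cite{Si}.

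Let $\eta_k$ be a limit distribution of $\mu_k$ on $\widehat{G}$. Pass to a subsequence along which $h(\mu_k)$ tends to its lower limit and $\eta_k$ converges to some $\eta$. Then $\eta$ is $\mu$-stationary. By Lemma \ref{L:KL} and the hypothesis, its projection to each $\Lip_S$ computes the drift. By Lemma \ref{L:KL} again and Proposition \ref{P:cayley}, $h(\eta) = h(\mu)$.

The laws of $(g_1, \xi)$ converge weakly, and so do the products of their marginals. Relative entropy is jointly lower semicontinuous, so
$$h(\mu) = h(\eta) \leq \liminf_k h(\eta_k) \leq \liminf_k h(\mu_k). \qedhere$$
\end{proof}

\subsection{Nonpositive curvature}

For actions on CAT(0) spaces no change of metric is needed.

\begin{proposition} \label{P:cat0}
Let $G$ act continuously by isometries on a CAT(0) space $Y$, let $o \in Y$, and suppose that $d(g,g') := d_Y(go, g'o)$ is temperate. Then $d$ is narrow.
\end{proposition}

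\begin{proof}
Put $a := |g|$, $b := d(g,x)$, $c := |x|$ and $D := a + b - c \leq 2a$. Let $y$ be the point of the segment $[o, xo]$ at distance $\min\{a,c\}$ from $o$. We claim that $d_Y(go, y)^2 \leq 2aD$. If $0 < a \leq c$, then comparison with a Euclidean triangle gives
$$d_Y(go,y)^2 \leq \frac{a}{c} \big( b^2 - (c-a)^2 \big) = aD \, \frac{b + c - a}{c} \leq 2aD.$$
If $a > c$, then $d_Y(go,y) = b \leq D \leq 2a$. The case $a = 0$ is trivial.

So for integers $R, r \geq 1$, the set $\{ g : |g| \leq R, \ D \leq r \}$ is covered by $R+1$ sets of diameter at most $2\sqrt{2Rr} + 2$. Its Haar measure is therefore at most
$$C R \, e^{C\sqrt{Rr}} \leq C R \, e^{\epsilon R/2 + C^2 r/(2\epsilon)},$$
with $C$ independent of $x$. Summing over $R$ and $r$ shows that Definition \ref{D:narrow} holds for any $s > C^2/(2\epsilon)$.
\end{proof}

If $Y$ is proper and $\ell > 0$, then $x_n o$ converges to a point of the visual boundary \cite{KM}, and $\varphi_{x_n}$ converges to its Busemann function. So Corollary \ref{C:narrow} contains the identification of the Poisson boundary for these actions, obtained in \cite{KM, FT}.

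\subsection{Closed subgroups}

\begin{proposition}
The restriction of a narrow metric to a closed subgroup $H$ is narrow.
\end{proposition}

\begin{proof}
Let $m_H$ be a left Haar measure on $H$, let $U$ be a compact neighbourhood of $e$ in $G$, and let $\Psi$ be the integrand in Definition \ref{D:narrow}. There is $C$, independent of $x$, such that $\Psi(y) \leq C \Psi(yu)$ for all $y \in G$ and $u \in U$. Hence
$$m(U) \int_H \Psi \, dm_H \leq C \int_G \Psi(g) \, m_H(H \cap gU^{-1}) \, dm(g) \leq C \, m_H(H \cap UU^{-1}) \int_G \Psi \, dm. \qedhere$$
\end{proof}

Thus the metric of Theorem \ref{T:main} also serves every measure with finite first moment which is spread-out on some closed subgroup. This includes the measures with finite first moment on all discrete subgroups of $G$.

\subsection{Measures of finite entropy}

Let $G$ be a countable group, not necessarily finitely generated, and let $\mu$ have finite entropy. Choose a symmetric probability measure $\kappa \geq \mu/3$ of full support, and set
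$$|g|_0 := \inf \Big\{ \sum_i \big( 1 - \log \kappa(s_i) \big) \ : \ g = s_1 \cdots s_k, \ k \geq 0 \Big\}.$$
Then $\sum_g e^{-|g|_0} \leq \sum_k e^{-k}$, so this metric is temperate. The first moment of $\mu$ is at most $1 + \log 3 + H_1$. Therefore Theorem \ref{T:main} applies to every measure of finite entropy, provided that the metric is allowed to depend on the measure. The next section shows that this dependence cannot be avoided.

\section{Sharpness of the moment condition}

On the lamplighter group, a walk which randomizes long intervals of lamps often enough forgets their values. This is the mechanism of an example of Kaimanovich \cite{Ka83}, in which the entropy is infinite. We replace the uniform measure on the configurations of each interval by a small random sample. The entropy becomes finite, which forces a non-trivial boundary, as in \cite{Er}. But a given countable family of test functions does not notice the change.

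\begin{proof}[Proof of Theorem \ref{T:sharp}]
Write $G = L \rtimes \langle t \rangle$, where $L = \bigoplus_{\ZZ} \ZZ/2\ZZ$, and let $a_0 \in L$ be the lamp at $0$. For $k \geq 0$ set $R_k := k 2^k$ and $M_k := 16^k$. Let $L_k$ be the subgroup of configurations supported in $[-2R_k, 2R_k]$. Choose a table $(f_{k,j})$, with $k \geq 0$ and $1 \leq j \leq M_k$, whose entries are independent and such that $f_{k,j}$ is uniform in $L_k$.

Given the table, let $\mu$ be the law of
$$f_{K,J} \, a_0^{\sigma} \, t^{\omega}.$$
Here $\PP(K = k) = 2^{-k-1}$, and given $K$ the index $J$ is uniform in $\{1, \dots, M_K\}$. The variables $\sigma$ and $\omega$ are independent of $(K,J)$ and of each other: $\sigma$ is uniform in $\{0,1\}$, and $\omega$ equals $1$ with probability $2/3$ and $-1$ otherwise. We write $K_i, J_i, \sigma_i, \omega_i$ for the variables used at step $i$, and $s_i := \omega_1 + \dots + \omega_i$. The support of $\mu$ contains $t$, $t^{-1}$ and $a_0 t$, so it generates $G$ as a semigroup.

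(1) The entropy of $\mu$ is at most that of $(K,J,\sigma,\omega)$, which is finite. The word length of an increment is $O(R_K + 1)$, and $\sum_k 2^{-k} R_k^p < \infty$ for $0 < p < 1$.

(2) Given all the variables except the $\sigma_i$, the lamps of $x_n$ at the distinct sites among $s_0, \dots, s_{n-1}$ are independent fair bits. There are at least $s_{n-1}$ such sites. So $H_n \geq \frac{n-1}{3} \log 2$, and $h(\mu) > 0$. Since the entropy is finite, the Poisson boundary is non-trivial \cite{KV, De80}.

(3) We show that this holds for almost every table. Fix $a \in L$ and a continuous function $\Phi$ on $X$ with $|\Phi| \leq 1$. Consider
$$\Delta_n := \int \big( \Phi(ago) - \Phi(go) \big) \, d\mu^{*n}(g)$$
as a function of the table. Define $k = k(n)$ by $R_k \leq n < R_{k+1}$. Let $\overline{\Delta}_n$ be the average of $\Delta_n$ over the $k$th row of the table, the other rows being fixed.

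A given entry of the $k$th row is used during the first $n$ steps with probability at most $n/M_k$. So changing it changes $\Delta_n$ by at most $4n/M_k$. By the Efron--Stein inequality, the mean square of $\Delta_n - \overline{\Delta}_n$ is at most $8n^2/M_k$. Since
$$\sum_n \frac{n^2}{M_{k(n)}} \leq \sum_k \frac{R_{k+1}^3}{16^k} < \infty,$$
we have $\Delta_n - \overline{\Delta}_n \to 0$ for almost every table.

Let $E_n$ be the event that $K_i = k$ for some $i \leq R_k$, and that for the first such $i$ the entry $f_{k,J_i}$ is used at no other step up to time $n$. It does not depend on the table, and
$$\PP(E_n^c) \leq (1 - 2^{-k-1})^{R_k} + n/M_k \leq e^{-k/2} + n/M_k \to 0.$$
On $E_n$, condition on the variables of all steps, and on all entries of the table except $f_{k,J_i}$. As $L$ is abelian, $x_n$ is then uniform on a coset $L'y$, where $L' := t^{s_{i-1}} L_k t^{-s_{i-1}}$. We have $|s_{i-1}| < R_k$, so $a \in L'$ as soon as $a$ is supported in $[-R_k, R_k]$. In that case $ax_n$ and $x_n$ have the same conditional law. Hence $|\overline{\Delta}_n| \leq 2\PP(E_n^c)$ for large $n$, and $\Delta_n \to 0$ for almost every table.

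Fix a table for which this holds for all $a \in L$, and for all $\Phi$ in a countable dense subset of the unit ball of $C(X)$. Then every limit point $\eta$ in (3) is $L$-invariant and stationary. As $L$ is normal, the measures $t^{\pm 1}\eta$ are also $L$-invariant, so stationarity reads
$$\eta = \tfrac23 \, t\eta + \tfrac13 \, t^{-1}\eta.$$
For continuous $\Phi$, the sequence $u_j := \int \Phi \, d(t^j\eta)$, $j \in \ZZ$, is thus a bounded solution of $u_j = \frac23 u_{j+1} + \frac13 u_{j-1}$. The general solution is $A + B2^{-j}$, so $u_j$ is constant. Therefore $t\eta = \eta$, and $\eta$ is $G$-invariant.
\end{proof}

\end{document}
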